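\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\SL}{SL}

\begin{document}
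\title{Heegner cycles of level one at Eisenstein primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a cuspidal eigenform for $\SL_2(\Z)$ of weight $2r$ with $r$ odd, so that $L(f,r)=0$. The Beilinson--Bloch conjecture then predicts a null-homologous cycle of infinite order, defined over $\Q$, on the motive of $f$. We prove that such a cycle exists for every $f$. It is a Heegner cycle, and no nonzero multiple of it is algebraically equivalent to zero. For each $p\leq 7$ we show that the $p$-adic Bloch--Kato Selmer group of $f$ is one-dimensional and spanned by a Heegner cycle. We obtain similar results for a positive proportion of the quadratic twists of every level one eigenform, and for all of its unramified anticyclotomic twists over $\Q(\sqrt{-7})$ and $\Q(\sqrt{-11})$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a newform of weight $2r$ and trivial character, let $p$ be a prime, and fix an embedding $\iota_p:\overline{\Q}\hookrightarrow\overline{\Q}_p$. Let $V_f$ be the $p$-adic Galois representation of $f$, twisted so that $V_f\simeq V_f^*(1)$. The motive of $f$ is cut out from a Kuga--Sato variety of dimension $2r-1$ \cite{scholl}. Null-homologous cycles of codimension $r$ on this variety have Abel--Jacobi images in $\rH^1(\Q,V_f)$, and we write $\rH^1_{\rm alg}(\Q,V_f)$ for their span. The conjectures of Beilinson--Bloch and Bloch--Kato \cite{BK} predict that
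\begin{equation}\label{BBK}
{\rm ord}_{s=r}L(f,s)=\dim\rH^1_{\rm alg}(\Q,V_f)=\dim\Sel(\Q,V_f),\tag{BBK}
\end{equation}
where $\Sel$ denotes the Bloch--Kato Selmer group.

For $r=1$, this is known in analytic rank at most one by the work of Gross--Zagier and Kolyvagin. For $r>1$, both halves of their argument have been generalized, but the two do not combine. Zhang \cite{zhang} expresses a central derivative as the height of a Heegner cycle. Nekov\'a\v{r} \cite{nekovar} bounds the Selmer group when the Abel--Jacobi image of that cycle is nonzero. It is not known that a nonzero height forces a nonzero Abel--Jacobi image, nor is there a general way to show that either one is nonzero.

Our main result concerns the forms of level one. Their root number is $(-1)^r$, so (\ref{BBK}) calls for a cycle whenever $r$ is odd.

\begin{thmintro}\label{thm:A}
Let $f\in S_{2r}(\SL_2(\Z))$ be a normalized eigenform with $r$ odd, and let $p\leq 7$. Then, for every choice of $\iota_p$,
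\[
\dim\rH^1_{\rm alg}(\Q,V_f)=\dim\Sel(\Q,V_f)=1.
\]
A generator is given by the Heegner cycle of discriminant $D$, where
\begin{equation}\label{pairs}
(p,D)=(2,-7),\ (3,-11),\ (5,-19),\ (7,-19).\tag{disc}
\end{equation}
\end{thmintro}

No weight and no eigenform is excluded, and nothing is assumed about $L'(f,r)$. In particular, the second equality in (\ref{BBK}) holds for these forms at these primes.

\begin{corintro}\label{cor:B}
Let $r>1$ be odd. The Hecke translates of the Heegner cycle of discriminant $-11$ are defined over $\Q$. Modulo algebraic equivalence over $\overline{\Q}$, they span a $\Q$-vector space of dimension at least $\dim S_{2r}(\SL_2(\Z))$.
\end{corintro}

Schoen \cite{schoen} was the first to detect Heegner cycles in a Griffiths group. Their nonvanishing is known for almost all characters of suitable anticyclotomic towers \cite{CH,burungale}, but such results do not reach a prescribed character. For ordinary forms of root number $-1$, Skinner and Urban \cite{SU} constructed nonzero Selmer classes, which are not known to come from cycles.

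\subsection{The method}

As in the work of Castella--Grossi--Lee--Skinner \cite{CGLS} and Castella--Grossi--Skinner \cite{CGS}, we work at an Eisenstein prime $p$ that splits in an imaginary quadratic field $K$, and we reduce both the analytic and the algebraic side to characters. Their hypotheses fail here. Our forms are not ordinary, and for $p=2,3$ the residual characters are exactly those excluded in \cite{CGS}.

By a formula of Bertolini--Darmon--Prasanna \cite{BDP}, a Heegner cycle has nonzero $f$-component once the $p$-adic modular function
\[
\theta^{-r}f^\flat=\sum_{p\nmid n}n^{-r}a_n(f)q^n
\]
has nonzero sum over the corresponding CM points. By a theorem of Serre, every level one eigenform is Eisenstein at every $p\leq 7$. Hence, as $f$ and $r$ vary, these functions have at most three reductions for each such $p$. For $p=2,3$ the only one is $1/j$, which has no zero on the ordinary locus. Infinitely many nonvanishing statements thus follow from a finite computation. The upper bound for the Selmer group comes from a descent, so no Euler system is needed.

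\subsection{Application to twists}

For a fundamental discriminant $d$, let $\chi_d$ be the associated character and $h(d)$ the class number of $\Q(\sqrt d)$. Put $d^*=d$ if $d<0$, and $d^*=-3d$ if $d>0$. The root number of $f\otimes\chi_d$ is the sign of $(-1)^rd$.

\begin{thmintro}\label{thm:C}
Let $f\in S_{2r}(\SL_2(\Z))$ be any normalized eigenform, and let $p=3$. Let $d\equiv 2\pmod 3$ be a fundamental discriminant with $(-1)^rd<0$ and $3\nmid h(d^*)$. Then $\Sel(\Q,V_f\otimes\chi_d)$ is one-dimensional and spanned by the class of a Heegner cycle. These $d$ have lower density at least $3/16$ among the twists of root number $-1$.
\end{thmintro}

For $K=\Q(\sqrt{-7})$ or $\Q(\sqrt{-11})$, the unramified anticyclotomic Hecke characters of $K$ are given by $\xi_m((\alpha))=(\alpha/\bar\alpha)^m$ for $m\in\Z$. We can treat all pairs $(f,m)$.

\begin{thmintro}\label{thm:D}
Let $(p,K)$ be $(2,\Q(\sqrt{-7}))$ or $(3,\Q(\sqrt{-11}))$, and let $f\in S_{2r}(\SL_2(\Z))$ be any normalized eigenform.
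\begin{itemize}
\item[(i)] If $|m|\geq r$, then $L(f/K,\xi_m,r)\neq 0$ and $\Sel(K,V_f\otimes\xi_m)=0$.
\item[(ii)] If $|m|<r$, then $L(f/K,\xi_m,r)=0$, and $\Sel(K,V_f\otimes\xi_m)$ is one-dimensional and spanned by the class of a generalized Heegner cycle.
\end{itemize}
\end{thmintro}

\subsection{Relation to previous works, and what is not proved}

The closest earlier work is that of Kriz \cite{kriz}. He proved a general congruence between the $p$-adic $L$-functions of Bertolini--Darmon--Prasanna and of Katz at Eisenstein primes, and derived criteria for generalized Heegner cycles to be nontrivial. The idea of detecting cycles by such a congruence is his. What is added here is that in level one the nonvanishing can be verified for all weights at once, and matched with an upper bound for the Selmer group.

The use of class numbers prime to $3$ in Theorem~\ref{thm:C} follows Kriz--Li \cite{KL}; see also Kohnen \cite{kohnen} for central values in level one. The nonvanishing in Theorem~\ref{thm:D}(i) amounts to that of all Taylor coefficients of $f$ at a CM point. For $f=\Delta$, results of this kind are due to O'Sullivan--Risager \cite{OR}. The descent in Sect.~\ref{sec:Sel} is classical.

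Our results fall short of (\ref{BBK}) in two ways: we do not show that $L'(f,r)\neq 0$, and we say nothing about Selmer groups at $p>7$. They are also confined to level one and its twists, so their scope is narrower than that of the main conjecture proved in \cite{CGS}. Greenberg's $\mu=0$ conjecture, the natural sequel to that work, is not advanced here; see \cite{GZ,HY,LY} for recent work on it.

\subsection{Outline of the paper}

In Sect.~\ref{sec:Lp} we compute the relevant CM values modulo $p$. In Sect.~\ref{sec:Sel} we bound the Selmer groups from above. In Sect.~\ref{sec:cycles} we introduce the cycles and relate them to the CM values. The theorems are deduced in Sect.~\ref{sec:proofs}.

\section{$p$-adic modular forms at CM points}\label{sec:Lp}

From now on, $f=\sum a_nq^n\in S_{2r}(\SL_2(\Z))$ is a normalized eigenform; in particular $r\geq 6$. We view $\overline{\Q}$ inside $\C$. Let $L/\Q_p$ be a finite extension containing the coefficients of all eigenforms of weight $2r$. Let $\cO$ be the ring of integers of the completed maximal unramified extension of $L$, with uniformizer $\varpi\in L$. We write $\omega$ for the mod $p$ cyclotomic character.

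Let $K$ be an imaginary quadratic field of discriminant $D<-4$ in which $p=\fp\bar\fp$ splits, with $\fp$ induced by $\iota_p$. For a fractional ideal $\fa$, the curve $A_\fa=\C/\fa$ has a model over $\cO$ with good ordinary reduction, and its canonical subgroup is $A_\fa[\fp]$.

\subsection{Eisenstein congruences}

Let $\VV$ be Katz's ring of $p$-adic modular functions of tame level one over $\cO$, with poles allowed at the cusp \cite[Ch.~V]{katz}. Its elements are functions of an elliptic curve together with a trivialization of its formal group. We use the following standard facts.
\begin{itemize}
\item An element of $\VV$ is divisible by $\varpi^n$ if its $q$-expansion is.
\item The operator $\theta=q\,d/dq$ preserves $\VV$ and raises weights by $2$.
\item The operator $\varphi:h(q)\mapsto h(q^p)$ preserves $\VV$ and weights. It is induced by the quotient by the canonical subgroup.
\end{itemize}
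Fix a trivialization of each $A_\fa$ over $\cO$. For $h$ of weight $0$, the value $h(A_\fa)$ does not depend on this choice. Since $A_\fa$ has good reduction, $\Delta(A_\fa)\in\cO^\times$.

Put $f^\flat=(1-a_p\varphi+p^{2r-1}\varphi^2)f$. For every $i\in\Z$, the series
\[
\theta^if^\flat=\sum_{p\nmid n}n^ia_nq^n=\lim_{s\to\infty}\theta^{i+(p-1)p^s}f
\]
is an element of $\VV$ of weight $2r+2i$.

\begin{thm}[Serre \cite{serre}]\label{thm:serre}
Let $p\leq 7$. There are integers $a,b$ with $a+b\equiv 2r-1\pmod{p-1}$ such that $a_\ell\equiv\ell^a+\ell^b\pmod\varpi$ for all primes $\ell\neq p$. In particular, the residual constituents of $V_f$ are powers of $\omega$.
\end{thm}

\begin{prop}\label{prop:23}
If $p\leq 3$, then $\theta^if^\flat\equiv\Delta\pmod\varpi$ for all $i\in\Z$. Hence $\theta^if^\flat(A_\fa)$ is a unit.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:serre} and the Hecke relations, $a_n\equiv\sigma_1(n)$ for $p\nmid n$. If $n\equiv 2\pmod 3$, then $3\mid\sigma_1(n)$, as one sees by pairing each divisor $e$ with $n/e$. So for both primes, $n^ia_n\equiv\sigma_1(n)$ whenever $p\nmid n$. The same holds for $\Delta=\sum\tau(n)q^n$. Finally $\Delta\equiv\Delta^\flat$, because $\tau(2)=-24$ and $\tau(3)=252$.
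\end{proof}

\subsection{The limit formula}

Consider the series
\[
g=\sum_{p\nmid n}\sigma_{-1}(n)q^n,\qquad u=\Delta/\varphi(\Delta)\in\VV^\times.
\]
Viewing $\Delta$ as a function of lattices, we have
\[
u_\fa:=u(A_\fa)=p^{12}\,\Delta(\fa)/\Delta(\fp^{-1}\fa).
\]
These numbers lie in the Hilbert class field of $K$, and each generates the ideal $\bar\fp^{12}$. The Galois group permutes them through the Artin map \cite[Ch.~12]{lang}.

\begin{lemma}\label{lem:log}
Let $p$ be odd. Then $g\in\VV$, and
\[
g(A_\fa)=-\frac{1}{24p}\bigl(p\log_pu_\fa-\log_pu_{\fp^{-1}\fa}\bigr).
\]
In particular, if $\fp=(\pi)$ is principal, then $g(A_\fa)=-\frac{p-1}{2p}\log_p\bar\pi$.
\end{lemma}

\begin{proof}
The product formula gives $\log(\Delta/q)=-24\sum_{n\geq1}\sigma_{-1}(n)q^n$. Applying $(1-\varphi)(p-\varphi)$, we get
\[
u^p/\varphi(u)=\exp(-24p\,g)
\]
as $q$-series. The left side is therefore congruent to $1$ modulo $24p$ in $\VV$, and we may take its logarithm there. Now evaluate at $A_\fa$. If $\fp=(\pi)$, then $u_\fa=\bar\pi^{12}$ for all $\fa$.
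\end{proof}

\subsection{Nonvanishing modulo $p$}

For a character $\chi$ of the class group of $K$ with $\chi^2=1$, put
\[
\cL(f,\chi)=\sum_{[\fa]}\chi(\fa)\,\theta^{-r}f^\flat(A_\fa)\in\cO.
\]
Up to normalization, this is a value of the square-root $p$-adic $L$-function of \cite{BDP} outside its range of interpolation.

\begin{prop}\label{prop:unit}
For $(p,D)$ as in {\rm(\ref{pairs})}, the value $\cL(f,1)$ is a unit.
\end{prop}

\begin{proof}
Each of these fields has class number one, so the sum has a single term, at a curve $A$. For $p\leq 3$ we apply Proposition~\ref{prop:23}.

Let $p=5$ or $7$. By Theorem~\ref{thm:serre}, $\theta^{-r}f^\flat$ is congruent to one of the series
\[
G_{a,b}=\sum_{p\nmid n}\Bigl(\sum_{ee'=n}e^a{e'}^{\,b}\Bigr)q^n,\qquad a+b\equiv-1\pmod{p-1}.
\]
The unordered pair $\{a,b\}$ is $\{0,-1\}$ or $\{1,2\}$ for $p=5$, and it is $\{0,-1\}$, $\{1,4\}$ or $\{2,3\}$ for $p=7$.

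We have $G_{0,-1}=g$. By Lemma~\ref{lem:log}, $g(A)$ is a unit if $\bar\pi^{p-1}\not\equiv 1\pmod{p^2}$. For $p=5$, take $\bar\pi$ to be the unit root of $X^2-X+5$. Then $\bar\pi\equiv-4$ and $\bar\pi^4\equiv 6\pmod{25}$. For $p=7$, take the unit root of $X^2-3X+7$. Then $\bar\pi\equiv 17$ and $\bar\pi^6\equiv 22\pmod{49}$.

Next, the classical congruences $\tau(n)\equiv n\sigma_1(n)\pmod 5$ and $\tau(n)\equiv n\sigma_3(n)\pmod 7$ say that $G_{1,2}\equiv\Delta\pmod 5$ and $G_{1,4}\equiv\Delta\pmod 7$. These cases follow because $\Delta(A)$ is a unit.

It remains to treat $G_{2,3}\equiv\sum n^2\sigma_1(n)q^n\pmod 7$. Ramanujan's differential equations give
\[
\sum n^2\sigma_1(n)q^n=-\tfrac1{24}\theta^2E_2=-\tfrac{1}{1728}\bigl(E_2^3-3E_2E_4+2E_6\bigr).
\]
Modulo $7$ we have $1728\equiv-1$, $E_6\equiv 1$, $E_2\equiv E_4^2$ and $E_4^3\equiv 1-\Delta$. Hence
\[
G_{2,3}\equiv(E_4^3-1)(E_4^3-2)\equiv\Delta(1+\Delta).
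\]
Also $\Delta\equiv\Delta/E_6^2=1/(j-1728)$, and $j(A)=-96^3\equiv 1$. Thus $\Delta(A)\equiv 4$, and $\Delta(A)(1+\Delta(A))\equiv 6$ is a unit.
\end{proof}

\begin{prop}\label{prop:genus}
Let $p=3$. Let $d_+>0>d_-$ be coprime fundamental discriminants, both congruent to $2$ modulo $3$. Put $D=d_+d_-$, and let $\chi$ be the associated genus character. Then $\cL(f,\chi)$ is a unit if and only if $3\nmid h(-3d_+)h(d_-)$.
\end{prop}

\begin{proof}
Note that $3$ splits in $K$ and $\chi(\fp)=-1$. The proof of Proposition~\ref{prop:23} shows that $\theta^{-r}f^\flat\equiv g$. Put $U=\prod_{[\fa]}u_\fa^{\chi(\fa)}$. Lemma~\ref{lem:log} gives
\begin{equation}\label{eq:U}
\cL(f,\chi)\equiv-\tfrac{1}{18}\log_3U\pmod\varpi.
\end{equation}

The number $U$ is a unit on which $G_K$ acts through $\chi$. It therefore lies in $\Q(\sqrt{d_+},\sqrt{d_-})$, whose unit group has rank one. So a power of $U$ is a power of the fundamental unit $\varepsilon>1$ of $\Q(\sqrt{d_+})$. To find the exponent we use Kronecker's limit formula \cite[Ch.~20--21]{lang}:
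\[
\sum_{[\fa]}\chi(\fa)\log\bigl(\mathbf{N}(\fa)^6|\Delta(\fa)|\bigr)=-12L'(\chi,0)=-12\,h(d_+)\,h'\log\varepsilon.
\]
Here $h'=L(\chi_{d_-},0)$, which is $h(d_-)$ unless $d_-=-4$, when it is $1/2$. Since $\chi(\fp)=-1$, we get $\log|U|=-24\,h(d_+)h'\log\varepsilon$. The same relation then holds for $\log_3$, and (\ref{eq:U}) becomes
\[
\cL(f,\chi)\equiv\tfrac43\,h(d_+)\,h'\log_3\varepsilon=\pm\tfrac12\sqrt{d_+}\;h'\,L_3(1,\chi_{d_+}).
\]
The last equality is the $3$-adic class number formula \cite[Thm.~5.24]{washington}. Finally, by \cite[Thm.~5.11, Cor.~5.13]{washington},
\[
L_3(1,\chi_{d_+})\equiv L_3(0,\chi_{d_+})=h(-3d_+)\pmod 3.\qedhere
\]
\end{proof}

\begin{rem}
Since $\Delta\equiv 1/j\pmod 3$, the formula can be tested directly. For $D=-20$ the singular moduli are $632000\pm282880\sqrt5\equiv 2\pm\sqrt5$. The difference of their inverses is $2\sqrt5$ modulo $3$, and so is $\frac23\log_3\frac{1+\sqrt5}{2}$.
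\end{rem}

\section{Selmer groups}\label{sec:Sel}

\subsection{Descent}

Let $F$ be a number field, $S$ a finite set of places containing those above $p\infty$, and $v$ a prime above $p$. We say that a $G_{F,S}$-module $M$ is \emph{detected at $v$} if $\rH^0(G_{F,S},M)=\rH^0(F_v,M)$ and the restriction map
\[
\rH^1(G_{F,S},M)\rightarrow\rH^1(F_v,M)
\]
is injective.

\begin{lemma}\label{lem:devissage}
Let $U$ be a representation of $G_{F,S}$ over $L$. If its residual constituents are detected at $v$, then $\rH^1(G_{F,S},U)\rightarrow\rH^1(F_v,U)$ is injective.
\end{lemma}

\begin{proof}
By the four lemma applied to the long exact sequences, an extension of two modules detected at $v$ is detected at $v$. So for a stable lattice $T\subset U$, each $T/\varpi^nT$ is detected at $v$. Pass to the inverse limit and invert $p$.
\end{proof}

\begin{prop}\label{prop:detect}
In each of the following cases, $M$ is detected at every $v\mid p$, for every $i\in\Z$.
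\begin{itemize}
\item[(a)] $F=\Q$, $p\leq 7$, $S=\{p,\infty\}$, and $M=\F_p(\omega^i)$.
\item[(b)] $F=\Q$, $p=3$, $S=\{w\mid 3d\infty\}$, and $M=\F_3(\chi_d\omega^i)$, where $d\equiv 2\pmod 3$ and $3\nmid h(d^*)$.
\item[(c)] $(p,F)$ is as in Theorem~\ref{thm:D}, $S=\{w\mid p\infty\}$, and $M=\F_p(\omega^i)$.
\end{itemize}
\end{prop}

\begin{proof}
In each case the character is trivial at $v$ only if it is trivial. This gives the condition on $\rH^0$.

(a) For $p=2$, the classes of $-1$ and $2$ are independent in $\Q_2^\times/\Q_2^{\times2}$. For odd $p$, a class that is trivial at $p$ restricts to an everywhere unramified homomorphism on $G_{\Q(\mu_p)}$. This homomorphism is zero, because $\Q(\mu_p)$ has class number one. As $p\nmid[\Q(\mu_p):\Q]$, the class is zero.

(b) For $\ell\mid d$, both $M$ and its Cartier dual are ramified at $\ell$, so $\rH^1(\Q_\ell,M)=0$. A class that is trivial at $3$ therefore restricts to an unramified homomorphism over $\Q(\sqrt d)$ or $\Q(\sqrt{-3d})$, according to the parity of $i$. Both fields have class number prime to $3$. For the imaginary one this is our hypothesis, and for the real one it then follows from Scholz's theorem \cite[Thm.~10.10]{washington}.

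(c) By symmetry we may take $v=\fp=(\pi)$, where $\pi,\bar\pi$ are the roots of $X^2-X+p$. Then $\pi$ is a uniformizer of $F_v=\Q_p$. Moreover $\bar\pi\equiv 3\pmod 8$ if $p=2$, and $\bar\pi\equiv 7\pmod 9$ if $p=3$. Since $F$ has class number one, the restriction map for $M=\mu_p$ is
\[
\langle-1,\pi,\bar\pi\rangle\otimes\F_p\longrightarrow\Q_p^\times\otimes\F_p,
\]
and the congruences show that it is injective. The only other case is $p=3$ and $M=\F_3$. By class field theory, the kernel is then ${\rm Hom}(\cO_{F,\bar\fp}^\times/\langle-1,\pi\rangle,\F_3)$. This vanishes because $\pi\equiv 7\pmod{\bar\fp^2}$ is not a cube.
\end{proof}

\subsection{Upper bounds}

Let $U$ be one of $V_f$, $V_f\otimes\chi_d$ or $V_f\otimes\xi_m$, in the cases (a), (b), (c) respectively. At a prime $w\nmid p$, it is potentially unramified and pure of weight $-1$, so $\rH^1(F_w,U)=0$. Thus $\Sel(F,U)$ consists of the classes in $\rH^1(G_{F,S},U)$ that are crystalline above $p$, and enlarging $S$ does not change it.

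\begin{cor}\label{cor:upper}
In all three cases $\dim\Sel(F,U)\leq 1$. In case {\rm(c)} with $|m|\geq r$, we have $\Sel(F,U)=0$.
\end{cor}

\begin{proof}
In case (c), let $A/K$ have complex multiplication by $\cO_K$. Up to inversion, $\xi_1$ is the ratio of the two characters occurring in $T_pA$, whose product is cyclotomic. Since $p\leq 3$, it reduces to $\omega$. By Theorem~\ref{thm:serre}, Proposition~\ref{prop:detect} and Lemma~\ref{lem:devissage}, in all cases we get an injection
\[
\Sel(F,U)\hookrightarrow\rH^1_f(F_v,U)
\]
for each $v\mid p$, where the target is the Bloch--Kato finite subspace.

Here $F_v=\Q_p$, and $U$ is crystalline and pure of weight $-1$ \cite{scholl}, so $\rH^0(F_v,U)=0$. Give $\Q_p(1)$ the Hodge--Tate weight $1$. By \cite[Cor.~3.8.4]{BK}, the dimension of $\rH^1_f(F_v,U)$ is the number of positive Hodge--Tate weights of $U$. The weights of $V_f$ are $r$ and $1-r$. Twisting by $\xi_m$ shifts them by $m$ at one prime above $p$ and by $-m$ at the other. At the prime where the shift is $-|m|$, one weight is positive if $|m|<r$, and none is if $|m|\geq r$.
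\end{proof}

\section{Heegner cycles}\label{sec:cycles}

\subsection{The cycles}

Put $n=2r-2$. Choose an auxiliary prime $N\geq 5$, $N\neq p$, that splits in $K$ as $\fN\bar\fN$. For the fields in (\ref{pairs}) we take $N=23$. Let $W/\Q$ be the Kuga--Sato variety of dimension $n+1$ over $X_1(N)$. It has good reduction at $p$. Let $e_W$ be the projector of \cite[\S2.1]{BDP}. Its image in cohomology is concentrated in the middle degree, and we put
\[
H=e_W\rH^{2r-1}_{\rm\acute{e}t}(W_{\overline\Q},L(r)).
\]
For the Hecke and diamond operators away from $N$, the $f$-isotypic summand $H[f]$ is a sum of copies of $V_f$. Viewed at level $N$, the form $f$ defines a de Rham class $\omega_f$ on $W$.

Let $\mathcal{H}$ be the set of points $x=(A,P)\in Y_1(N)(\overline\Q)$ such that ${\rm End}(A)=\cO_K$ and $P$ generates $A[\fN]$ or $A[\bar\fN]$. We normalize the action of $\cO_K$ by its effect on the tangent space. The set $\mathcal{H}$ is stable under $G_\Q$, and it has $N-1$ points above each $A_\fa$. Its points are defined over an extension unramified at $p$.

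For $x=(A,P)\in\mathcal{H}$, the fibre of $W$ at $x$ is $A^n$. Writing $\Gamma_\alpha\subset A^2$ for the graph of $\alpha$, put
\[
C_x=(\Gamma_{\sqrt D}-\Gamma_{-\sqrt D})^{r-1}\subset A^n,\qquad Z_x=e_WC_x.
\]
The \emph{Heegner cycle} $Z_x$ is null-homologous of codimension $r$ on $W$. The \emph{generalized Heegner cycle} $\Upsilon_x$ on $W\times A^n$ is the image of the diagonal of $A^n\times A^n$ under $e_We_A$. Here $e_A$ is the projector onto ${\rm Sym}^n\rH^1(A)$; see \cite[\S2.3]{BDP}.

Let $\chi$ be the genus character of a factorization $D=d_+d_-$, where we allow $d_+=1$. Put $\chi(x)=\chi(\fa)$ if $x$ lies above $A_\fa$, and set
\[
Z_\chi=\sum_{x\in\mathcal{H}}\chi(x)Z_x.
\]
For $\chi=1$ this is the Heegner cycle of discriminant $D$ in the Introduction.

\begin{lemma}\label{lem:sign}
The group $G_\Q$ acts on $Z_\chi$ by $\chi_{d_+}$ if $r$ is odd, and by $\chi_{d_-}$ if $r$ is even.
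\end{lemma}

\begin{proof}
By the definition of $C_x$, we have $\sigma Z_x=\chi_D(\sigma)^{r-1}Z_{\sigma x}$ for $\sigma\in G_\Q$. Hence $G_K$ acts on $Z_\chi$ by $\chi$. Complex conjugation sends $A_\fa$ to $A_{\bar\fa}$, so it acts by $(-1)^{r-1}$. The even and odd extensions of $\chi$ to $G_\Q$ are $\chi_{d_+}$ and $\chi_{d_-}$.
\end{proof}

\subsection{The $p$-adic Abel--Jacobi formula}

Write $\AJ$ for the \'etale Abel--Jacobi map. At primes above $p$ of good reduction its values are crystalline. Composing with localization at $\fp$, the Bloch--Kato logarithm and Poincar\'e duality gives a map $\AJ_p$, whose values are linear forms on the middle step of the Hodge filtration \cite[\S3.4]{BDP}. Both maps are compatible with correspondences.

For a differential $\omega_A\neq 0$ on $A$, let $\eta_A$ be the class in the other $\cO_K$-eigenline of $\rH^1_{\rm dR}(A)$ with $\langle\omega_A,\eta_A\rangle=1$. For a triple $y=(A,P,\omega_A)$, let $\fp*y$ be its quotient by $A[\fp]$, as in \cite[\S1.4]{BDP}. This operation induces a permutation of $\mathcal{H}$.

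\begin{thm}[Bertolini--Darmon--Prasanna]\label{thm:BDP}
For $0\leq j\leq n$ and $y=(A,P,\omega_A)$ above $x\in\mathcal{H}$, put
\[
J_j(y)=\AJ_p(\Upsilon_x)\bigl(\omega_f\wedge\omega_A^j\eta_A^{n-j}\bigr).
\]
There are constants $c_1,c_2$, independent of $y$, such that
\[
j!\cdot\theta^{-1-j}f^\flat(A,\omega_A)=J_j(y)+c_1J_j(\fp*y)+c_2J_j(\fp^2*y).
\]
\end{thm}

\begin{proof}
This combines Lemmas~3.22 and 3.23 and Proposition~3.24 of \cite{BDP}. Since $f$ is old at level $N$, we recall what the argument uses. First, for any cusp form of level $N$, the $J_j(y)$ are the components at $x$ of the Coleman primitive of $\omega_f$. Second, a quadratic polynomial in Frobenius carries $\omega_f$ to $\omega_{f^\flat}$. It carries the Coleman primitive to the rigid analytic primitive of $\omega_{f^\flat}$, whose components are the forms $j!\,\theta^{-1-j}f^\flat$. This step needs only that $f$ is an eigenvector for $T_p$ with trivial character. It requires neither ordinarity nor any inequality between $p$ and the weight.
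\end{proof}

\begin{cor}\label{cor:AJ}
If $\cL(f,\chi)\neq 0$, then $\AJ(Z_\chi)$ gives a nonzero class in $\Sel(\Q,V_f\otimes\chi_d)$, where $d=d_+$ for $r$ odd and $d=d_-$ for $r$ even.
\end{cor}

\begin{proof}
The class of $\Gamma_{\sqrt D}-\Gamma_{-\sqrt D}$ is $\pm2\sqrt D\,(\omega_A\otimes\eta_A+\eta_A\otimes\omega_A)$, with a universal sign. So the class of $e_AC_x$ is $c\,\omega_A^{r-1}\eta_A^{r-1}$, for a constant $c\neq 0$ depending only on $D$ and $r$. Intersecting with $W\times C_x$ and projecting to $W$ sends $\Upsilon_x$ to $Z_x$. By functoriality,
\[
\AJ_p(Z_x)(\omega_f)=c\,J_{r-1}(x),
\]
where we note that $J_{r-1}$ does not depend on $\omega_A$.

Now multiply the identity of Theorem~\ref{thm:BDP} for $j=r-1$ by $\chi(x)$, and sum over $\mathcal{H}$. This gives
\[
c\,(r-1)!\,(N-1)\,\cL(f,\chi)=\bigl(1+c_1\chi(\fp)+c_2\bigr)\AJ_p(Z_\chi)(\omega_f).
\]
Hence $\AJ_p(Z_\chi)(\omega_f)\neq 0$.

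By Lemma~\ref{lem:sign}, we may view $\AJ(Z_\chi)$ as a class in $\rH^1(\Q,H\otimes\chi_d)$. It is crystalline at $p$, since $\chi_d$ is unramified there. The adjoint of $T_\ell$ is $\langle\ell\rangle^{-1}T_\ell$, so $\omega_f$ pairs trivially with all isotypic summands other than that of $f$. The class therefore has a nonzero component in $H[f]\otimes\chi_d$, and hence in one of the copies of $V_f\otimes\chi_d$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Forms of level one}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Since $r$ is odd, $Z_1$ is defined over $\Q$ by Lemma~\ref{lem:sign}. By Proposition~\ref{prop:unit} and Corollary~\ref{cor:AJ}, it gives a nonzero class in $\Sel(\Q,V_f)$. By Corollary~\ref{cor:upper}, this class spans the Selmer group, which contains $\rH^1_{\rm alg}(\Q,V_f)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
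Take $p=3$. Let $Z$ be a cycle over $\Q$ that is algebraically equivalent to zero over $\overline\Q$. Over some number field $F$, it is the image under a correspondence of a divisor of degree zero on a curve $B$. So the $f$-component of $\AJ(Z)$ over $F$ comes from a $G_F$-map $\rH^1_{\rm\acute{e}t}(B_{\overline\Q},L(1))\rightarrow H[f]$. The source has Hodge--Tate weights $0,1$, and the target has weights $r,1-r$. The map is therefore zero. Since restriction to $F$ is injective, the $f$-component of $\AJ(Z)$ vanishes.

Thus the map from cycles to $\bigoplus_f\rH^1(\Q,H[f])$ factors through algebraic equivalence. The image of $Z_1$ has a nonzero component for every eigenform $f$ of level one and weight $2r$. These forms have distinct systems of eigenvalues away from $N$. So the Hecke translates of this image span an $L$-vector space of dimension at least $\dim S_{2r}(\SL_2(\Z))$.
\end{proof}

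\subsection{Quadratic twists}

We use the following case of a theorem of Nakagawa--Horie \cite{NH}, which refines that of Davenport--Heilbronn. Let $a,M$ be positive integers. Assume that each odd prime $\ell\mid(a,M)$ satisfies $\ell^2\mid M$ and $\ell^2\nmid a$. If $M$ is even, assume that $4\mid M$ and $a\equiv 1\pmod 4$. Then, among the negative fundamental discriminants congruent to $a$ modulo $M$, those with class number prime to $3$ have lower density at least $1/2$.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We first choose a fundamental discriminant $d'\equiv 2\pmod 3$, coprime to $d$ and of the opposite sign, with $3\nmid h(d'^*)$. If $d>0$, we apply the theorem above to the conditions $d'\equiv 2\pmod 3$ and $d'\equiv 1\pmod{4d}$. If $d<0$, we apply it to $-3d'\equiv 3\pmod 9$ and $-3d'\equiv 1\pmod{4d}$.

Put $\{d_+,d_-\}=\{d,d'\}$. Then $\cL(f,\chi)\neq 0$ by Proposition~\ref{prop:genus}. Since $(-1)^rd<0$, Corollary~\ref{cor:AJ} gives a nonzero class in $\Sel(\Q,V_f\otimes\chi_d)$. It is a generator by Corollary~\ref{cor:upper}.

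Among the fundamental discriminants of a given sign, those congruent to $2$ modulo $3$ have density $3/8$. As $d$ runs over these, $d^*$ runs over the negative fundamental discriminants congruent to $2$ modulo $3$ (for $d<0$), or to $3$ modulo $9$ (for $d>0$). The same theorem now gives the lower density $3/16$.
\end{proof}

\subsection{Anticyclotomic twists}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Fix $A/K$ with complex multiplication by $\cO_K$ and good reduction above $p$. By Proposition~\ref{prop:23},
\begin{equation}\label{eq:all}
\theta^if^\flat(A)\neq 0\qquad\text{for all }i\in\Z.
\end{equation}
Since $K$ has class number one, $A/A[\fp]\simeq A$. In view of Corollary~\ref{cor:upper}, it remains to treat the $L$-values and to produce the classes.
\smallskip

\noindent\emph{Step 1}. Let $|m|=r+i$ with $i\geq 0$. We have
\[
\theta^if^\flat=\bigl(1-a_pp^i\varphi+p^{2r-1+2i}\varphi^2\bigr)\theta^if.
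\]
By homogeneity, each term on the right takes at $A$ a value that is a multiple of $\theta^if(A)$. So $\theta^if(A)\neq 0$ by (\ref{eq:all}).

At an ordinary CM point, $\theta^if$ and the Maass--Shimura derivative $\delta^if$ take the same algebraic value \cite[Prop.~1.12]{BDP}. Hence $\delta^if(A)\neq 0$. As the class number is one, this value is a nonzero multiple of the toric period of $\delta^if$ against $\xi_m$ or $\xi_{-m}$. These two characters give the same $L$-function. By Waldspurger's theorem \cite{waldspurger}, a nonzero toric period forces $L(f/K,\xi_m,r)\neq 0$.
\smallskip

\noindent\emph{Step 2}. Let $|m|<r$. The root number is then $-1$ \cite[\S4.1]{BDP}, so the central value vanishes. The cycle $\Upsilon=\sum_P\Upsilon_{(A,P)}$, where $P$ runs over the generators of $A[\fN]$, is defined over $K$. Its Abel--Jacobi image is a crystalline class with coefficients in
\[
H\otimes{\rm Sym}^n\rH^1_{\rm\acute{e}t}(A_{\overline\Q},L)(r-1)=\bigoplus_{|m|<r}H\otimes\xi_m.
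\]
The $n+1$ summands are the eigenspaces of a generator $\pi$ of $\fp$, acting diagonally on $A^n$. Under the de Rham comparison they correspond bijectively to the lines spanned by $\omega_A^j\eta_A^{n-j}$.

The operation $\fp*$ permutes the points $P$ and rescales $\omega_A$. Summing the identity of Theorem~\ref{thm:BDP} over $P$, we see that $\theta^{-1-j}f^\flat(A)$ is a multiple of
\[
\AJ_p(\Upsilon)\bigl(\omega_f\wedge\omega_A^j\eta_A^{n-j}\bigr).
\]
By (\ref{eq:all}), this number is nonzero for every $0\leq j\leq n$. Hence $\AJ(\Upsilon)$ has a nonzero component in $\Sel(K,V_f\otimes\xi_m)$ for every $|m|<r$.
\end{proof}

\end{document}
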